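\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{conjecture}{Conjecture}
\def\RR{{\mathbb R}}\def\EE{{\mathbb E}}\def\PP{{\mathbb P}}\def\FF{{\mathbb F}}
\def\UU{{\mathbb U}}\def\VV{{\mathbb V}}\def\KK{{\mathbb K}}
\def\pE{\widetilde{\mathbb E}}
\def\A{{\mathbf A}}\def\B{{\mathbf B}}\def\D{{\mathbf D}}\def\E{{\mathbf E}}
\def\F{{\mathbf F}}\def\G{{\mathbf G}}\def\bH{{\mathbf H}}\def\I{{\mathbf I}}
\def\bL{{\mathbf L}}\def\M{{\mathbf M}}\def\N{{\mathbf N}}\def\bP{{\mathbf P}}
\def\Q{{\mathbf Q}}\def\R{{\mathbf R}}\def\bS{{\mathbf S}}\def\T{{\mathbf T}}
\def\U{{\mathbf U}}\def\V{{\mathbf V}}\def\W{{\mathbf W}}\def\X{{\mathbf X}}
\def\Y{{\mathbf Y}}\def\Z{{\mathbf Z}}\def\one{{\mathbf 1}}
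\def\bD{{\boldsymbol\Delta}}\def\bG{{\boldsymbol\Gamma}}\def\bXi{{\boldsymbol\Xi}}
\def\Lr{\bL^{\rm row}}\def\Lc{\bL^{\rm col}}
\def\eps{\varepsilon_0}\def\tr{{\rm tr}}\def\lmax{l_{\max}}
\def\taus{\tau_{\rm stat}}
\newcommand\fro[1]{\|#1\|_{\rm F}}
\newcommand\inp[2]{\langle #1,#2\rangle}

\begin{document}
\title{Robust Low-rank Matrix and Tensor Estimation\\ with a Rank-free Breakdown Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An adversary overwrites a fraction $\alpha$ of every row and column of a $d\times d$ matrix of rank $r$. Existing guarantees for efficient recovery require $\alpha=O(1/r)$, even when the singular subspaces are random. We show that for such matrices the limit is $\min\{1,\sqrt d/r\}$. A polynomial-time algorithm corrects a constant fraction of adversarial entries for every $r\le\sqrt d$, and a fraction $d^{1/2-\gamma}/r$ for larger ranks, where $\gamma>0$ is any constant. The exponent cannot be improved unless the planted sparse vector conjecture fails, although a constant fraction is statistically correctable up to rank $r\asymp d$. For $r\le\sqrt d$, the constant breakdown point persists when only $n\asymp d(r+\log^2d)$ entries are observed. This is the number of degrees of freedom, up to a constant factor, once $r\ge\log^2d$. Under noise of scale $\sigma$, which need not have a mean, the mean squared error is $O(\sigma^2(rd/n+\alpha))$, and the first term is the oracle rate. The algorithm starts from zero and converges linearly, with no sample splitting and no condition on the singular values. The results follow from deterministic conditions on the subspaces and extend to Tucker tensors.
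\end{abstract}

\section{Introduction}
Let $\M^*\in\RR^{d_1\times d_2}$ be an unknown matrix of rank at most $r$, and put $d=\max\{d_1,d_2\}$. Each entry is revealed independently with probability $p$. Write $\Omega$ for the set of revealed positions and $n=pd_1d_2$ for its expected size. The data are
\begin{equation}\label{eq:model}
Y_{ij}=M^*_{ij}+\xi_{ij}+S_{ij},\qquad (i,j)\in\Omega .
\end{equation}
The noise $\bXi=(\xi_{ij})$ may be heavy-tailed. The outliers $\bS$ are placed on $\Omega$ by an adversary who knows $\M^*$, $\Omega$ and $\bXi$. We require only that $\bS$ be {\it $\alpha$-sparse}: it has at most $\alpha pd_2$ nonzero entries in each row and at most $\alpha pd_1$ in each column. Model (\ref{eq:model}) is trace regression with measurement matrices $e_ie_j^\top$. It is known as {\it robust PCA} when $p=1$ and as {\it robust matrix completion} otherwise. We call the largest $\alpha$ that a method tolerates its {\it breakdown point}.

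For Gaussian measurement matrices, \cite{SLCX} showed that a locally convergent algorithm for the absolute loss attains the optimal rate under heavy-tailed noise from $n\asymp rd$ observations. The sub-gradient method they analyzed goes back to work on model (\ref{eq:model}) \citep{CA}, where the theory is much weaker. A constant fraction of outliers can be corrected if their locations are random \citep{CLMW,Li,CFMY}. For adversarial locations, both convex methods \citep{CSPW,HKZ,CJSC} and non-convex methods \citep{Net,Yi,CGJ} are guaranteed only when $\alpha=O(1/(\mu r))$, where $\mu$ is the incoherence parameter. Noise brings further losses. The bounds of \cite{KLT} and \cite{EvdG} involve the size of the entries of $\M^*$, so they do not vanish with the noise. Bounds proportional to the noise \citep{CFMY,WF} need $n\gtrsim r^2d$, with additional powers of the condition number and a lower bound on the signal strength.

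The bound $1/(\mu r)$ is usually regarded as optimal. Indeed, a matrix with $r$ constant diagonal blocks is incoherent and is itself $(1/r)$-sparse. This example relies on singular subspaces that contain sparse vectors, and a typical subspace contains none. It therefore leaves a basic question open: {\it how many adversarial entries can be corrected efficiently in a typical low-rank matrix, and from how many observations?}

We answer this question with an algorithm that we call {\it repair and merge}. Each iteration builds two rough estimates. The error of the first is concentrated on a few entries of every row, and the error of the second on a few entries of every column. Neither error need be smaller than the current one. A convex program then merges the two estimates into one with half the current error. The program searches over matrices that are certified to nearly annihilate every sparse vector.

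The paper makes three contributions. First, for random singular subspaces we raise the breakdown point from order $1/r$ to a constant when $r\le\sqrt d$, and to $d^{1/2-\gamma}/r$ beyond (Theorem~\ref{thm:full} and Corollary~\ref{cor:random}). Second, for $r\le\sqrt d$ we obtain the constant breakdown point together with the sample size $d(r+\log^2d)$ and an error proportional to the noise, with no moment condition (Theorem~\ref{thm:mc}). To our knowledge, this sample size is new even without noise and outliers. Third, we show that any polynomial improvement of the breakdown point would refute the planted sparse vector conjecture (Theorem~\ref{thm:hard}).

Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:general} gives its deterministic analysis. Section~\ref{sec:app} treats random subspaces, missing entries and heavy-tailed noise. Lower bounds appear in Section~\ref{sec:limits} and tensors in Section~\ref{sec:tensor}. The Appendix contains the proofs.

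\section{Spread Subspaces and the Repair-and-Merge Algorithm}\label{sec:alg}
For a vector or a matrix $x$, let $|x|_q$ be the {\it normalized} entrywise norm, so that $|x|_q^q$ is the average of the $q$-th powers of the absolute entries. The Euclidean and operator norms are written $\|\cdot\|$, and the nuclear norm $\|\cdot\|_*$. The $i$-th row of $\X$ is $\X_i$, and $\bP_\VV$ is the orthogonal projector onto a subspace $\VV$. We fix $\eps=10^{-7}$ and make no attempt to optimize constants.

A symmetric $D\times D$ matrix $\Q$ with $0\preceq\Q\preceq\I$ is {\it $\eta$-spread} if $x^\top\Q x\le\eps^2\|x\|^2$ for all $x$ with at most $k=\lfloor\eta D\rfloor$ nonzero entries. Since $\Q^2\preceq\Q$, such $x$ satisfy $\|\Q x\|\le\eps\|x\|$. A subspace is $\eta$-spread if its projector is. Similar notions are used by \cite{GLR} and \cite{Kel}.

The $\eta$-spread matrices form a convex set, which we replace by a tractable subset. A {\it pseudo-expectation of degree $\ell$} is a linear functional $\pE$ on the polynomials of degree at most $\ell$ in $(w,x)\in\RR^D\times\RR^D$. It satisfies $\pE1=1$, is nonnegative on squares, and vanishes on multiples of
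$$w_j^2-w_j\ \ (j\le D),\qquad \textstyle\sum_jw_j-k,\qquad\|x\|^2-1 .$$
Nonnegativity on squares gives the Cauchy--Schwarz inequality for $\pE$. With $z=(w_jx_j)_{j\le D}$, define
$$\KK_\ell(\eta)=\big\{0\preceq\Q\preceq\I:\ \pE\,z^\top\Q z\le\eps^2\text{ for all }\pE\text{ of degree }\ell\big\}.$$
Evaluation at a point satisfying the constraints is a pseudo-expectation, so all members of $\KK_\ell(\eta)$ are $\eta$-spread. We write $\KK_\infty(\eta)$ for the set of all $\eta$-spread matrices. Taking $D=d_2$, the merging step is
\begin{equation}\label{eq:merge}
{\rm Merge}(\Lr,\Lc)=\Lr\widehat\Q,\qquad\widehat\Q\in\underset{\Q\in\KK_\ell(\eta)}{\arg\min}\ |\Lc-\Lr\Q|_2 .
\end{equation}
Algorithm~\ref{alg:full} combines it with trimming by rows and columns, a device used by \cite{Yi}.

\begin{algorithm}[h]
\caption{Repair and merge, all entries observed}\label{alg:full}
\begin{algorithmic}
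\STATE{Set $\M_0=0$.}
\FOR{$l=0,1,\ldots,\lmax-1$}
\STATE{Form $\Lr$ from $\Y$: in each row, replace the $\lfloor\eta d_2/2\rfloor$ entries farthest from $\M_l$ by those of $\M_l$.}
\STATE{Form $\Lc$ in the same way, replacing $\lfloor\eta d_1/2\rfloor$ entries in each column.}
\STATE{Set $\M_{l+1}={\rm Merge}(\Lr,\Lc)$.}
\ENDFOR
\end{algorithmic}
\end{algorithm}

\paragraph*{Computation.} Separation from $\KK_\ell(\eta)$ is a semidefinite program of size $d^{O(\ell)}$, so (\ref{eq:merge}) is solvable in polynomial time for fixed $\ell$. As is customary, we state results for exact minimizers. The proofs only compare a minimizer with one feasible point, so an accuracy that is small relative to the target error suffices. Our main case is $\ell=8$, and we claim polynomial running time rather than practical speed.

\section{General Convergence Performance}\label{sec:general}
The analysis uses the singular subspaces of $\M^*$ and never its singular values.

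\begin{assumption}\label{as:spread}
$\M^*=\bP_\UU\M^*\bP_\VV$, where $\UU\subset\RR^{d_1}$ is $\eta$-spread and $\bP_\VV\in\KK_\ell(\eta)$.
\end{assumption}

\begin{proposition}\label{prop:merge}
Under Assumption~\ref{as:spread}, let $\Lr=\M^*+\bH$ and $\Lc=\M^*+\bH'$. Suppose that $|\bP_\UU\bH'|_2\le\delta$ and that $|\bH\Q|_2\le\delta$ for all $\Q\in\KK_\ell(\eta)$. Then
$$|{\rm Merge}(\Lr,\Lc)-\M^*|_2\le5\delta+2\sqrt{\delta|\bH'|_2}.$$
\end{proposition}

If $\bH$ has sparse rows and $\bH'$ has sparse columns, then $\delta$ is a tiny fraction of their size. This gives global linear convergence.

\begin{theorem}\label{thm:full}
Let $p=1$, let Assumption~\ref{as:spread} hold, and let $\bS$ be $(\eta/2)$-sparse. For every matrix $\bXi$, the iterates of Algorithm~\ref{alg:full} satisfy
$$|\M_l-\M^*|_2\le2^{-l}|\M^*|_2+54|\bXi|_2 .$$
\end{theorem}

A fourth moment condition implies Assumption~\ref{as:spread}. Call $\VV\subset\RR^D$ {\it $K$-flat} if $|v|_4\le K|v|_2$ for all $v\in\VV$, where $K\ge1$. Equivalently, the polynomial
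$$K^4D^{-1}\|z\|^4-\textstyle\sum_j(\bP_\VV z)_j^4$$
is nonnegative. If it is a sum of squares, call $\VV$ {\it certifiably $K$-flat}. A subspace of dimension at most $r$ is {\it $\mu$-incoherent} if $\max_j\|\bP_\VV e_j\|^2\le\mu r/D$, where $\mu\ge1$.

\begin{lemma}\label{lem:flat}
Let $\eta=\eps^8K^{-4}$.
\begin{enumerate}
\item[(1)] A $K$-flat subspace $\VV$ is $\eta$-spread. If it is certifiably $K$-flat, then $\bP_\VV\in\KK_8(\eta)$.
\item[(2)] A $\mu$-incoherent subspace is certifiably $(\mu r)^{1/4}$-flat.
\item[(3)] If $\VV_1$ and $\VV_2$ are certifiably $K_1$-flat and $K_2$-flat, then $\VV_1\otimes\VV_2$ is certifiably $K_1K_2$-flat.
\end{enumerate}
\end{lemma}

\paragraph*{Comparison with prior works.} The breakdown point is thus at least of order $K^{-4}$. By part (2), this recovers the known order $1/(\mu r)$ for every incoherent matrix, and it is larger whenever $K^4\ll\mu r$. Certifiable moment bounds entered robust statistics through \cite{HL} and \cite{KSS}, who treat corruption of whole samples. Here every row and every column may be corrupted.

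\section{Applications}\label{sec:app}
\subsection{Robust PCA with random singular subspaces}
\begin{lemma}\label{lem:random}
There are absolute constants $c,C>0$ with the following property. Fix $\gamma\in(0,1/2)$, and let $\VV\subset\RR^d$ be a uniformly random subspace of dimension $r\le cd$. With probability $1-o(1)$:
\begin{enumerate}
\item[(1)] $\VV$ is $c$-spread, and it is $\mu$-incoherent with $\mu r\le C(r+\log d)$;
\item[(2)] if $r\le\sqrt d$, then $\VV$ is certifiably $C$-flat;
\item[(3)] if $r\ge\sqrt d$, then $\bP_\VV\in\KK_\ell(d^{1/2-\gamma}/r)$ for a degree $\ell=O(1/\gamma)$.
\end{enumerate}
\end{lemma}

Part (2) is due to \cite{BBH}, and certificates in the range of part (3) were first obtained by \cite{DHPT}. We include short proofs of the forms needed here. Theorem~\ref{thm:full} and the two lemmas yield the next result.

\begin{corollary}\label{cor:random}
Let $d_1=d_2=d$, $p=1$ and $\bXi=0$. Suppose that the column and row spaces of $\M^*$ are each uniformly distributed, with dimension $r\le cd$. The singular values are arbitrary. With probability $1-o(1)$, Algorithm~\ref{alg:full} with $\eta=2\alpha$ converges linearly to $\M^*$ for every $\alpha$-sparse $\bS$ in each of the following cases, where $c'>0$ is an absolute constant:
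\begin{enumerate}
\item[(1)] $r\le\sqrt d$, $\alpha=c'$ and $\ell=8$;
\item[(2)] $r\ge\sqrt d$, $\alpha=d^{1/2-\gamma}/(2r)$ and $\ell=O(1/\gamma)$;
\item[(3)] $\alpha=c'$ and $\ell=\infty$, with no bound on the running time.
\end{enumerate}
\end{corollary}

\subsection{Absolute loss with missing entries and heavy-tailed noise}
\begin{assumption}\label{as:flat}
$\M^*=\bP_\UU\M^*\bP_\VV$, where $\UU$ and $\VV$ have dimension at most $r$ and are $\mu$-incoherent and $K$-flat. Moreover, $\VV$ is certifiably $K$-flat.
\end{assumption}

We take $\ell=8$ and use the following constants, which depend only on $K$:
$$\eta=\eps^8K^{-4},\qquad\lambda=\eps\sqrt\eta,\qquad\alpha_0=(\lambda/30)^2 .$$

\begin{assumption}[Heavy-tailed noise]\label{as:noise}
The $\xi_{ij}$ are independent of each other and of $\Omega$. There are $\sigma\ge0$ and $b\ge1$ such that, for all $i,j$ and $z\in\RR$,
$$\PP(|\xi_{ij}|>\sigma)\le\alpha_0,\qquad\EE\big(|\xi_{ij}-z|-|\xi_{ij}|\big)\ge\phi(z)/b .$$
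Here $\phi(z)=\min\{z^2/\sigma,|z|\}$, read as $|z|$ when $\sigma=0$.
\end{assumption}

The second condition holds if the noise has median zero and density at least $1/(b\sigma)$ on $[-\sigma,\sigma]$. Gaussian, Student and Cauchy noise are covered, with $\sigma$ a constant multiple of the scale parameter. The noiseless case has $\sigma=0$ and $b=1$.

Put $\Omega_i=\{j:(i,j)\in\Omega\}$, and for a set $J$ of columns let $|x|_J=(pd_2)^{-1}\sum_{j\in J}|x_j|$. Algorithm~\ref{alg:mc} replaces trimming with least absolute deviation fits.

\begin{algorithm}[h]
\caption{Repair and merge with missing entries}\label{alg:mc}
\begin{algorithmic}
\STATE{\textbf{Input}: the data, $r,\mu,K,\sigma$, and radii $s_l>0$. Set $\M_0=0$.}
\FOR{$l=0,1,\ldots,\lmax-1$}
\STATE{Global fit: let $\bL$ minimize $\sum_\Omega|Y_{ij}-L_{ij}|$ subject to $|\bL-\M_l|_2\le s_l$ and $\|\bL-\M_l\|_*\le\sqrt{2rd_1d_2}\,s_l$.}
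\STATE{Row fit: for each $i$, let $a_i$ minimize $|\Y_i-a^\top\bL|_{\Omega_i}+\lambda|a^\top\bL-\bL_i|_2$ over $\|a\|^2\le\mu r/d_1$.}
\STATE{Row repair: set $\Lr_i=\bL_i$ if $|a_i^\top\bL-\bL_i|_1\le6\sigma$, and $\Lr_i=a_i^\top\bL$ otherwise.}
\STATE{Obtain $\Lc$ from $\bL$ by the last two steps with rows and columns exchanged.}
\STATE{Let $\M_{l+1}$ be a best rank-$r$ approximation of ${\rm Merge}(\Lr,\Lc)$.}
\ENDFOR
\end{algorithmic}
\end{algorithm}

The row fit writes each row as a combination of the rows of $\bL$ with a short coefficient vector. The next lemma shows that such combinations cannot overfit, however $\bL$ depends on the data. It is the reason why the sample size is linear in $r$ and the data can be reused.

\begin{lemma}\label{lem:sample}
Let Assumption~\ref{as:flat} hold, and let $C_0$ be large enough in terms of $K$. If
\begin{equation}\label{eq:n}
n\ge C_0\,d\,(\mu r+\sqrt{\mu r}\log d),
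\end{equation}
then the following statement and its transpose hold with probability at least $1-d^{-10}$. Let $\A\in\RR^{d_1\times d_1}$ satisfy $\max_i\|\A_i\|^2\le\mu r/d_1$, let $\E$ and $\W$ be any matrices such that the rows of $\W-\A\E$ lie in $\VV$, and let $t\in\RR^{d_1}$. Then there is a vector $\zeta\ge0$ with $|\zeta|_2\le\alpha_0|\E|_2$ such that
$$\Big||\W_i+t_i\one|_{\Omega_i}-|\W_i+t_i\one|_1\Big|\le\alpha_0\big(|\W_i|_2+|t_i|\big)+\zeta_i\qquad\text{for all }i .$$
\end{lemma}

\begin{theorem}\label{thm:mc}
Let Assumptions~\ref{as:flat} and \ref{as:noise} hold. There are $c_0,C_0,C_1>0$, depending only on $K$ and $b$, such that the following holds when $\alpha\le c_0$ and $n$ satisfies (\ref{eq:n}). Take any $\bar s>|\M^*|_2$ and run Algorithm~\ref{alg:mc} with
$$s_l=\max\{2^{-l}\bar s,\ \taus\},\qquad\taus=C_1\sigma\Big(\sqrt{rd/n}+\sqrt\alpha\Big).$$
With probability at least $1-(\lmax+2)d^{-10}$, simultaneously for all $\alpha$-sparse $\bS$,
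$$|\M_l-\M^*|_2\le s_l\qquad\text{for all }l\le\lmax .$$
In the noiseless case, $|\M_l-\M^*|_2\le2^{-l}\bar s$ holds for all $l\ge0$ with probability at least $1-3d^{-10}$.
\end{theorem}

For square matrices with random subspaces and $r\le\sqrt d$, Lemma~\ref{lem:random} makes $K$ an absolute constant, and $n\ge Cd(r+\log^2d)$ implies (\ref{eq:n}). Under Gaussian noise, $\sigma^2rd/n$ is the order of the mean squared error of an oracle that knows the tangent space at $\M^*$ \citep{CP}. We do not claim that the term $\sigma\sqrt\alpha$ is optimal. The bound $\bar s$ may be crude, since it enters only through the number of iterations, $\log_2(\bar s/\taus)$.

Without noise and outliers, arbitrary incoherent matrices can be completed from $O(\mu rd\log(2\mu r)\log d)$ entries by nuclear norm minimization \citep{DC}. A non-convex method needs the same number with the condition number inside the first logarithm \citep{CLY}. For subspaces with a regularity property close to ours, \cite{Kel} use $r^{1+o(1)}d$ entries up to logarithms. We borrow from them the plan of making partial progress and then fixing rows and columns. The analysis of the global fit follows the Rademacher argument of \cite{SS}, and the row-wise and column-wise repairs resemble the decoding of expander codes \citep{SiSp}.

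\section{Computational Limits}\label{sec:limits}
The usual convex program cannot reach our breakdown point, however it is tuned.

\begin{proposition}\label{prop:pcp}
Let $\M^*$ be any $d\times d$ matrix of rank $r$. Let $\Y=\M^*+\bS$, where $\bS$ is the indicator of a $k\times k$ block with $k>d/\sqrt r$. Then there is no $\nu>0$ for which $\M^*$ minimizes $\|\bL\|_*+\nu\sum_{ij}|Y_{ij}-L_{ij}|$.
\end{proposition}

For general algorithms we use the planted sparse vector problem ${\rm PSV}(N,r,\rho)$. Let $x\in\RR^N$ have independent entries that are $N(0,1/\rho)$ with probability $\rho$ and zero otherwise. Let $\G\in\RR^{N\times r}$ be standard Gaussian and let $\mathbf O$ be a uniform orthogonal matrix of order $r+1$, all independent. Given $[x,\G]\mathbf O$, the task is to output a unit vector $\hat x$ with $|\inp{\hat x}{x}|\ge0.9\|x\|$.

\begin{conjecture}\label{conj}
Fix $\gamma>0$. If $\rho r\ge N^{1/2+\gamma}$ and $r\le N/2$, then no polynomial-time algorithm solves ${\rm PSV}(N,r,\rho)$ with probability $1-o(1)$.
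\end{conjecture}

Known methods stop at $\rho r\approx\sqrt N$ or earlier \citep{BKS,HSSS,MW}. \cite{MW} prove a matching low-degree lower bound when the nonzero entries have equal magnitude. That discrete variant is solvable by lattice reduction \citep{ZSWB}, which is why we state the conjecture for continuous entries.

\begin{theorem}\label{thm:hard}
Let $\M^*=\G_1\G_2^\top$ with independent standard Gaussian $\G_1,\G_2\in\RR^{d\times r}$, and let $\alpha d\to\infty$. Suppose that a polynomial-time algorithm, given $\M^*+\bS$, returns $\widehat\M$ with $|\widehat\M-\M^*|_2\le0.01$ with probability $1-o(1)$, uniformly over deterministic $\alpha$-sparse $\bS$. Then ${\rm PSV}(2d,r,\alpha/2)$ is solvable in polynomial time with probability $1-o(1)$.
\end{theorem}

Under Conjecture~\ref{conj}, Corollary~\ref{cor:random} and Theorem~\ref{thm:hard} identify the polynomial-time breakdown point for $r\le cd$ as $d^{o(1)}\min\{1,\sqrt d/r\}$. In particular, the exponent in the condition $r\le\sqrt d$ for a constant breakdown point is optimal. Above this rank there is a gap between computation and statistics, by Corollary~\ref{cor:random}(3).

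\section{Extension to Robust Low-rank Tensor Estimation}\label{sec:tensor}
Let $\M^*\in\RR^{d\times\cdots\times d}$ have order $m$. Suppose that its mode-$j$ fibers lie in a subspace $\UU_j$ of dimension at most $r$ that is $\mu$-incoherent and certifiably $K$-flat. Put $h=\lceil m/2\rceil$ and unfold $\M^*$ into a $d^h\times d^{m-h}$ matrix. Its columns lie in $\UU_1\otimes\cdots\otimes\UU_h$ and its rows in $\UU_{h+1}\otimes\cdots\otimes\UU_m$. Dimension and incoherence multiply under tensor products, and so does flatness by Lemma~\ref{lem:flat}(3). Each row and column of the unfolding is a disjoint union of fibers. This proves the following corollary.

\begin{corollary}\label{cor:tensor}
If all entries are observed without noise and at most a fraction $\eps^8K^{-4h}/2$ of each fiber is corrupted, then Algorithm~\ref{alg:full} applied to the unfolding converges linearly to $\M^*$. With missing entries and noise, Theorem~\ref{thm:mc} applies to the unfolding with $(d,r,\mu,K)$ replaced by $(d^h,r^h,\mu^h,K^h)$.
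\end{corollary}

For random factors with $r\le\sqrt d$, the breakdown point depends only on $m$. Earlier fiber-wise guarantees decay polynomially in $r$ \citep{DTMC}. The sample size and the noise rate here are those of the unfolding, and we do not claim that they are optimal for Tucker tensors.

\appendix
\section{Proofs for Main Results}
The published inequalities (T1)--(T5) used below are stated in Appendix~\ref{app:tools}. For polynomials, $f\preceq g$ means that $g-f$ is a sum of squares.

\subsection{Proof of Proposition~\ref{prop:merge}}
Put $\D=\M^*\widehat\Q-\M^*$, so that $\D=\bP_\UU\D$. We have
$$\Lc-\Lr\widehat\Q=\bH'-\D-\bH\widehat\Q,\qquad\Lc-\Lr\bP_\VV=\bH'-\bH\bP_\VV .$$
Since $\bP_\VV$ is feasible, $|\bH'-\D|_2\le|\bH'|_2+2\delta$. Square this and use $\inp{\D}{\bH'}=\inp{\D}{\bP_\UU\bH'}$ to get
$$|\D|_2^2-2\delta|\D|_2\le4\delta|\bH'|_2+4\delta^2 .$$
Hence $|\D|_2\le(1+\sqrt5)\delta+2\sqrt{\delta|\bH'|_2}$. The error of the output is $\D+\bH\widehat\Q$, and the claim follows.\qed

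\subsection{Proof of Theorem~\ref{thm:full}}
Let $e=|\M_l-\M^*|_2$ and $u=|\bXi|_2$, and write $\Lr=\Y-\widehat\bS$. The matrix $\widehat\bS$ minimizes $|\Y-\M_l-\widehat\bS|_2$ among matrices with at most $\lfloor\eta d_2/2\rfloor$ nonzero entries per row. Comparison with $\bS$ gives $|\Lr-\M_l|_2\le e+u$. Thus $\bH=\bS-\widehat\bS+\bXi$ satisfies $|\bH|_2\le2e+u$.

Each row of $\bS-\widehat\bS$ has at most $\eta d_2$ nonzero entries. So for every $\eta$-spread $\Q$,
$$|\bH\Q|_2\le\eps(2e+2u)+u\le\delta:=2\eps e+2u .$$
In the same way, $|\bH'|_2\le2e+u$ and $|\bP_\UU\bH'|_2\le\delta$. Proposition~\ref{prop:merge} and the inequality $2\sqrt{\delta h}\le8\delta+h/8$ give
$$|\M_{l+1}-\M^*|_2\le13\delta+(2e+u)/8\le e/2+27u .$$
Iterating this bound proves the theorem.\qed

\subsection{Proof of Lemma~\ref{lem:flat}}
(1) By duality and H\"older's inequality, a $K$-flat subspace satisfies
\begin{equation}\label{eq:dual}
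|\bP_\VV x|_2\le K|x|_{4/3}\le K\sqrt{|x|_1|x|_2}.
\end{equation}
If $x$ has at most $\eta D$ nonzero entries, then $|x|_{4/3}\le\eta^{1/4}|x|_2$. So $\VV$ is $\eta$-spread.

Now let $\pE$ have degree $8$ and put $y=\bP_\VV z$. Modulo the constraints, $1-\|z\|^4$ equals the sum of squares $(1+\|z\|^2)\sum_j(1-w_j)^2x_j^2$. Hence $\pE\|z\|^4\le1$. Two applications of Cauchy--Schwarz and the certificate give
$$\pE\,z^\top\bP_\VV z=\pE\sum_jx_jw_jy_j\le\Big(\pE\sum_jw_jy_j^2\Big)^{1/2}\le\Big(k\,\pE\sum_jy_j^4\Big)^{1/4}\le K\eta^{1/4}=\eps^2 .$$

(2) Multiply $(\bP_\VV z)_j^2\preceq(\mu r/D)\|z\|^2$ by $(\bP_\VV z)_j^2$, sum over $j$, and use $\|\bP_\VV z\|^2\preceq\|z\|^2$.

(3) Let $\bP_1,\bP_2$ be the projectors, $\Z$ a $D_1\times D_2$ matrix of variables, and $g$ a standard Gaussian vector. Then
$$\sum_{ij}(\bP_1\Z\bP_2)_{ij}^4\preceq\frac{K_2^4}{D_2}\sum_i\|(\bP_1\Z)_i\|^4=\frac{K_2^4}{3D_2}\EE_g\sum_i(\bP_1\Z g)_i^4\preceq\frac{K_1^4K_2^4}{3D_1D_2}\EE_g\|\Z g\|^4 .$$
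Finally, $\EE_g\|\Z g\|^4=\fro\Z^4+2\fro{\Z\Z^\top}^2\preceq3\fro\Z^4$ by Lagrange's identity.\qed

\section{Proofs for Applications}
\subsection{Proof of Lemma~\ref{lem:sample}}
Let $\delta_{ij}$ be the indicator of $(i,j)\in\Omega$, and let $\R=(\epsilon_{ij}\delta_{ij})$ with independent uniform signs $\epsilon_{ij}$. Put
$$q=\log d,\qquad\theta_1=\sqrt{pd_2(r+q)}+\sqrt{\mu r}\,q,\qquad\theta_2=\sqrt{pd}.$$
Since $pd\ge n/d\ge q$, (T2) and Chernoff's bound show that $\|\R\|$ has $L^q$ norm at most $C\theta_2$. The vector $\bP_\VV\R_i^\top$ is a sum of independent centered vectors of length at most $\sqrt{\mu r/d_2}$. Its variance in each direction is at most $p$, and its expected length is at most $\sqrt{pr}$. By (T3), $\sqrt{d_2}\|\bP_\VV\R_i^\top\|$ has $L^q$ norm at most $C\theta_1$. The same bound holds for $|\inp{\R_i}{\one}|$. A maximum over $i$ costs a factor $d^{1/q}=e$.

Apply (T1) to the absolute value function and to the set of matrices $\X=\B+t\one^\top+\F$ such that $\B=\B\bP_\VV$ and $\theta_1\sum_i(|\B_i|_2+|t_i|)+\theta_2\|\F\|_*\le1$. The supremum of $|\inp\R\X|$ over this set has $L^q$ norm at most $C$. By Markov's inequality and homogeneity, with probability at least $1-d^{-11}$,
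\begin{equation}\label{eq:hom}
\Big|\sum_i\big(|\X_i|_{\Omega_i}-|\X_i|_1\big)\Big|\le\alpha_0\sum_i\big(|\B_i|_2+|t_i|\big)+\frac{C\theta_2}{pd_2}\|\F\|_*
\end{equation}
for all $t$, $\F$ and $\B=\B\bP_\VV$. Here we used $C\theta_1/(pd_2)\le\alpha_0$, which follows from $pd_2\ge n/d$ and (\ref{eq:n}).

Given $\A,\E,\W,t$ as in the lemma, define
$$\zeta_i^\pm=\Big(\pm\big(|\W_i+t_i\one|_{\Omega_i}-|\W_i+t_i\one|_1\big)-\alpha_0(|\W_i|_2+|t_i|)\Big)_+ .$$
Fix a sign and let $\D={\rm diag}(\zeta^\pm)$. Apply (\ref{eq:hom}) to
$$\D(\W+t\one^\top)=\D\W\bP_\VV+(\D t)\one^\top+\D\A\E(\I-\bP_\VV).$$
The last term has nuclear norm at most $\fro{\D\A}\fro\E\le\sqrt{\mu r/d_1}\,\|\zeta^\pm\|\fro\E$. Therefore
$$\|\zeta^\pm\|^2\le\frac{C\theta_2}{pd_2}\sqrt{\frac{\mu r}{d_1}}\,\|\zeta^\pm\|\fro\E,\qquad\text{that is,}\qquad|\zeta^\pm|_2\le C\sqrt{\frac{\mu rd}{n}}\,|\E|_2\le\frac{\alpha_0}2|\E|_2 .$$
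Take $\zeta=\zeta^++\zeta^-$. The transposed statement has the same proof.\qed

\subsection{Proof of Theorem~\ref{thm:mc}}
Take $c_0\le\alpha_0$. Let $J_i\subset\Omega_i$ consist of the $j$ with $S_{ij}\ne0$ or $|\xi_{ij}|>\sigma$. By Chernoff's bound, with probability at least $1-d^{-10}$ every row has $\#\Omega_i\le2pd_2$ and $\#J_i\le3\alpha_0pd_2$, and the columns satisfy the analogous bounds. We work on this event and on the event of Lemma~\ref{lem:sample}.

Fix $l$, put $s=s_l$, and suppose that $|\M_l-\M^*|_2\le s$. We show that $|\M_{l+1}-\M^*|_2\le s/2$, which completes the induction because $s/2\le s_{l+1}$. Let $\omega=(\lambda/2K)^2\le\lambda$.

\medskip\noindent{\it Step 1. The global fit has small average absolute error.} The matrix $\M^*-\M_l$ has rank at most $2r$, so $\M^*$ is feasible. Hence $\E=\bL-\M^*$ belongs to
$$\mathcal W_s=\{\X:\ |\X|_2\le2s,\ \|\X\|_*\le2\sqrt{2rd_1d_2}\,s\}.$$
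Let $\tau=s/\sqrt\alpha$ and $\varphi_{ij}(z)=|\xi_{ij}-z|-|\xi_{ij}|-2(|z|-\tau)_+$, omitting the last term if $\alpha=0$. These functions are $3$-Lipschitz and vanish at zero. By (T1), (T2) and Markov's inequality, with probability at least $1-d^{-10}$,
\begin{equation}\label{eq:dev}
\sup_{\X\in\mathcal W_s}\Big|\sum_\Omega\varphi_{ij}(X_{ij})-p\sum_{ij}\EE\varphi_{ij}(X_{ij})\Big|\le C\sqrt{nrd}\,s .
\end{equation}
The radii are deterministic, so a union bound covers all $l<\lmax$. If $\bXi=0$, the event (\ref{eq:dev}) is the same for all $s$, by scaling.

There are at most $\alpha n$ outliers. Optimality of $\bL$ gives
$$\sum_\Omega\big(|\xi_{ij}-E_{ij}|-|\xi_{ij}|\big)\le2\sum_{S_{ij}\neq0}|E_{ij}|\le2\alpha n\tau+2\sum_\Omega(|E_{ij}|-\tau)_+,$$
so $\sum_\Omega\varphi_{ij}(E_{ij})\le2\sqrt\alpha\,ns$. For a vector or matrix $x$, let $\Phi(x)$ be the average of $\phi$ over its entries. Assumption~\ref{as:noise}, the bound $(|z|-\tau)_+\le z^2/(4\tau)$ and (\ref{eq:dev}) yield
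$$\Phi(\E)\le Cb\big(\sqrt{rd/n}+\sqrt\alpha\big)s .$$
Choose $c_0$ small and $C_0,C_1$ large. Since $s\ge\taus$, we obtain $\Phi(\E)\le\omega s$ and $\sigma\Phi(\E)\le\omega^2s^2$.

Splitting the entries of $x$ at magnitude $\sigma$ shows that $|x|_1\le\Phi(x)+\sqrt{\sigma\Phi(x)}$. In particular, $m_i:=\min\{|\E_i|_1,\sigma\}\le2\sqrt{\sigma\Phi(\E_i)}$. Thus
\begin{equation}\label{eq:step1}
|\E|_2\le2s,\qquad|\E|_1\le2\omega s,\qquad|m|_2\le2\omega s .
\end{equation}

\medskip\noindent{\it Step 2. The row fits.} Let $\A$ have rows $a_i^\top$, and put $\bD=\A\bL-\M^*$ and $\F=\bP_\UU\E$. The vector $a=\bP_\UU e_i$ is feasible for row $i$, and it gives $a^\top\bL=\M_i^*+\F_i$. Relative to $\M^*$, an error $z$ changes the absolute loss by at least $|z|-2\sigma$ on $\Omega_i\setminus J_i$, by at least $-|z|$ on $J_i$, and by at most $|z|$ anywhere. Optimality of $a_i$ therefore gives
\begin{equation}\label{eq:basic}
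|\bD_i|_{\Omega_i}-2|\bD_i|_{J_i}+\lambda|\bD_i|_2\le4\sigma+|\F_i|_{\Omega_i}+\lambda|\F_i|_2+2\lambda|\E_i|_2 .
\end{equation}
The rows of $\bD-\A\E=(\A-\I)\M^*$ lie in $\VV$. So Lemma~\ref{lem:sample} applies to $\bD$, and it also applies to $\F$:
$$|\bD_i|_{\Omega_i}\ge|\bD_i|_1-\alpha_0|\bD_i|_2-\zeta_i^{(1)},\qquad|\F_i|_{\Omega_i}\le|\F_i|_1+\alpha_0|\F_i|_2+\zeta_i^{(2)}.$$

To bound the sum over $J_i$, take $t_i=|\bD_i|_2/\sqrt{\alpha_0}$ and use
$$|z|\le t+(|z|-t)_+,\qquad(|z|-t)_+=\tfrac12|z-t|+\tfrac12|z+t|-t .$$
Apply Lemma~\ref{lem:sample} to the pairs $(\bD,t)$, $(\bD,-t)$ and $(0,t)$, the last with the zero matrix in place of $\E$. The average of $(|\Delta_{ij}|-t_i)_+$ over all $j$ is at most $\sqrt{\alpha_0}|\bD_i|_2/4$. Hence
$$|\bD_i|_{J_i}\le3\alpha_0t_i+\tfrac14\sqrt{\alpha_0}|\bD_i|_2+\alpha_0(|\bD_i|_2+2t_i)+\zeta^{(3)}_i\le7\sqrt{\alpha_0}|\bD_i|_2+\zeta_i^{(3)}.$$
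Each of the three vectors satisfies $|\zeta^{(\cdot)}|_2\le2\alpha_0s$. Substitute into (\ref{eq:basic}) and use $15\sqrt{\alpha_0}=\lambda/2$. With $N(x)=|x|_1+\frac\lambda2|x|_2$, we find
\begin{equation}\label{eq:row}
N(\bD_i)\le4\sigma+\rho_i,\qquad\rho_i:=|\F_i|_1+2\lambda\big(|\F_i|_2+|\E_i|_2\big)+\zeta_i^{(1)}+\zeta_i^{(2)}+2\zeta_i^{(3)}.
\end{equation}

Write $\E^j$ for the $j$-th column of $\E$. Minkowski's inequality, (\ref{eq:dual}), Cauchy--Schwarz and (\ref{eq:step1}) give
$$\Big(\frac1{d_1}\sum_i|\F_i|_1^2\Big)^{1/2}\le\frac1{d_2}\sum_j|\bP_\UU\E^j|_2\le K\sqrt{|\E|_1|\E|_2}\le2K\sqrt\omega\,s=\lambda s .$$
Since $|\F|_2\le|\E|_2\le2s$ and $8\alpha_0\le\lambda$, it follows that $|\rho|_2\le10\lambda s$.

\medskip\noindent{\it Step 3. The repair rule removes the term $4\sigma$.} Let $\bH=\Lr-\M^*$. If row $i$ is kept, then $\bH_i=\E_i$, and $|\E_i|_1\le10\sigma+\rho_i$ by (\ref{eq:row}). This implies $|\E_i|_1\le10m_i+\rho_i$. Also $\lambda|\E_i|_2\le\rho_i$, so $N(\bH_i)\le10m_i+2\rho_i$.

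If row $i$ is replaced, then $\bH_i=\bD_i$ and $6\sigma<|\E_i|_1+4\sigma+\rho_i$. So $|\E_i|_1\ge\sigma$ or $\rho_i\ge\sigma$, and either way $\sigma\le m_i+\rho_i$. Then (\ref{eq:row}) gives $N(\bH_i)\le4m_i+5\rho_i$.

The root mean square of $N(\bH_i)$ over $i$ is thus at most $20\omega s+50\lambda s\le70\lambda s$. Consequently
\begin{equation}\label{eq:H}
|\bH|_2\le140s,\qquad\Big(\frac1{d_1}\sum_i|\bH_i|_1^2\Big)^{1/2}\le70\lambda s .
\end{equation}
The same bounds hold for $\bH'=\Lc-\M^*$ and its columns.

\medskip\noindent{\it Step 4. Merging.} Split $x\in\RR^D$ into its $\lfloor\eta D\rfloor$ entries of largest magnitude and a remainder $x'$. The entries of $x'$ are at most $|x|_1/\eta$ in magnitude, so $|x'|_2^2\le|x|_1^2/\eta$. Hence every $\eta$-spread $\Q$ satisfies
$$|\Q x|_2\le\eps|x|_2+\eta^{-1/2}|x|_1 .$$
Assumption~\ref{as:spread} holds by Lemma~\ref{lem:flat}(1). By (\ref{eq:H}) and $\lambda=\eps\sqrt\eta$, Proposition~\ref{prop:merge} applies with $\delta=210\eps s$. The merged matrix has error at most $(1050\eps+343\sqrt{\eps})s\le s/4$. Passing to a best rank-$r$ approximation at most doubles this error.\qed

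\subsection{Proof of Lemma~\ref{lem:random}}
Realize $\VV$ as the range of a matrix $\U\in\RR^{d\times r}$ with independent rows $u_i\sim N(0,\I_r/d)$. With probability $1-o(1)$, its least singular value is at least $1/2$, and then $\bP_\VV\preceq4\U\U^\top$. Put $\Z_i=u_iu_i^\top-\I_r/d$. For every $\X$ we have $\EE\inp{\Z_i}\X^2\le2\fro\X^2/d^2$.

\medskip\noindent{\it Part (1).} A fixed submatrix of $k$ rows has norm above $(\sqrt k+\sqrt r+t)/\sqrt d$ with probability at most $e^{-t^2/2}$. Take $k=\lfloor cd\rfloor$ and $t^2=4k\log(ed/k)$. A union bound shows that $\VV$ is $c$-spread if $c$ is small enough. Incoherence follows from $\max_i\|u_i\|^2\le C(r+\log d)/d$.

\medskip\noindent{\it Part (2).} Certifiable flatness passes to subspaces, by substituting a projection of $z$ for $z$. So assume $r=\lfloor\sqrt d\rfloor$. The vectors $d\Z_i\in\RR^{r^2}$ have uniformly sub-exponential marginals. They all have length at most $Cr$, except with probability $e^{-r}$. By (T4), with probability $1-o(1)$ we have $\sum_i\inp{\Z_i}\X^2\le C\fro\X^2/d$ for all $\X$. A nonnegative quadratic form is a sum of squares, so
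$$\sum_i\inp{u_i}y^4\preceq2\sum_i\inp{\Z_i}{yy^\top}^2+\frac2d\|y\|^4\preceq\frac Cd\|y\|^4 .$$
Substitute $y=(\U^\top\U)^{-1}\U^\top z$, for which $\U y=\bP_\VV z$ and $\|y\|^2\preceq4\|z\|^2$.

\medskip\noindent{\it Part (3).} Here $k\le d^{3/2-\gamma}/r\le d^{1-\gamma}$. Define
$$\theta=\max\Big\{\frac rd,\ \max_i\|u_i\|^2\Big\},\qquad\beta=\max\Big\{\frac1d,\ \max_{i\ne j}|\inp{u_i}{u_j}|\Big\}\le\theta .$$
Gaussian tail bounds give $\theta\le2r/d$ and $\beta\le C\sqrt{r\log d}/d$ with probability $1-o(1)$. The same bounds hold, up to constants, in every fixed $L^q$ norm. Let $\N={\rm diag}(w)\U\U^\top{\rm diag}(w)$. It suffices to show that $\pE\,x^\top\N x\le\eps^2/4$ for all $\pE$.

Suppose first that $r>d^{1-\gamma}$. From $|\pE\,x_iw_jx_jw_i|\le\frac12\pE(x_i^2w_j+x_j^2w_i)$ we get $\pE\,x^\top\N x\le\theta+k\beta\le2c+o(1)$, which is enough for small $c$.

Now let $\sqrt d\le r\le d^{1-\gamma}$. Let $q$ be the least power of two with $q\ge4/\gamma$, and take $\ell=2q+2$. Constants may now depend on $q$. With $\bG=\sum_iw_iu_iu_i^\top$, repeated use of Cauchy--Schwarz gives
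$$(\pE\,x^\top\N x)^q\le\pE\,x^\top\N^qx\le\pE\,\tr\,\N^q=\pE\,\tr\,\bG^q .$$
We show that the right side is $o(1)$, uniformly in $\pE$. We use that the pseudo-moments $\pE\,w_{i_1}\cdots w_{i_v}$, for $v\le q$, are nonnegative and sum to $k^v$.

\medskip\noindent{\it Step 1. Decoupling.} Color the indices independently and uniformly with $q$ colors, and let $I_t$ be the class of color $t$. Define
$$\bG_t=q\sum_{i\in I_t}w_i\Z_i=\bG+\B_t-\B_t',\qquad\B_t=\sum_i(q1_{\{i\in I_t\}}-1)w_iu_iu_i^\top,\qquad\B_t'=\frac qd\sum_{i\in I_t}w_i\I_r .$$
Let $\FF(\X)$ be the average of $\pE\,\tr\,\X$ over the coloring, and put $[\X]=\FF(\X^q)^{1/q}$. For symmetric matrices that are linear in $w$, H\"older's inequality holds:
\begin{equation}\label{eq:holder}
|\FF(\X_1\cdots\X_q)|\le[\X_1]\cdots[\X_q].
\end{equation}
We prove it by the chessboard argument of \cite{FILS}. Take numbers $c_t>[\X_t]$. Among the words of length $q$ in the letters $\X_t/c_t$ that maximize $|\FF|$, choose one with a longest cyclic run of equal letters. Rotate it and split it into halves $\W_1\W_2$ so that the run ends where $\W_1$ ends. By Cauchy--Schwarz, $\W_1\W_1^\top$ is also a maximizer, and it is constant or has a run twice as long. So the chosen word is constant and the maximum is at most one. This proves (\ref{eq:holder}).

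Put $a=[\bG]$ and $a'=[\B_1]+[\B_1']$. Expanding the product $\bG_1\cdots\bG_q$ and using (\ref{eq:holder}) gives $|\FF(\bG_1\cdots\bG_q)-a^q|\le(a+a')^q-a^q$. If $a\ge4qa'$, the right side is at most $a^q/2$. Hence
\begin{equation}\label{eq:a}
a\le\max\big\{4qa',\ |2\FF(\bG_1\cdots\bG_q)|^{1/q}\big\}.
\end{equation}

\medskip\noindent{\it Step 2. $a'=o(1)$.} We have $[\B_1']^q\le r(qk/d)^q\le Cd^{1-\gamma q}$. In the expansion of $[\B_1]^q$, only tuples $(i_1,\ldots,i_q)$ in which each index occurs at least twice survive. Such a tuple has $v\le q/2$ distinct indices. Its trace is $\prod_t\inp{u_{i_t}}{u_{i_{t+1}}}$, read cyclically, and at least $v-1$ factors involve unequal indices. Since $\theta\le Cd^{-\gamma}$ and $k\beta\theta\le Cd^{-\gamma}$,
$$[\B_1]^q\le C\max_{v\le q/2}k^v\beta^{v-1}\theta^{q-v+1}=Ck\max_{v\le q/2}(k\beta\theta)^{v-1}\theta^{q-2v+2}\le Cd^{1-\gamma q/2}=o(1).$$

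\medskip\noindent{\it Step 3. The decoupled term.} Fix the coloring. Let $\T$ be the matrix with entries $\tr(\Z_{i_1}\cdots\Z_{i_q})$, $i_t\in I_t$, whose rows are indexed by the odd slots $t$ and whose columns by the even slots. By Cauchy--Schwarz,
\begin{equation}\label{eq:T}
|\pE\,\tr(\bG_1\cdots\bG_q)|\le q^qk^{q/2}\|\T\| .
\end{equation}
Let $\V_t$ have rows $v_i^\top={\rm vec}(\Z_i)^\top$, $i\in I_t$. The $\V_t$ are independent, and $\T$ is obtained from the multilinear form $\tr(\X_1\cdots\X_q)$ by applying $\V_t$ in slot $t$. For $d^{O(1)}$ fixed matrices $\A_\iota$ of size $d^{O(1)}$, apply (T5) to the block diagonal matrices $\bigoplus_\iota\A_\iota^\top(v_iv_i^\top\otimes\I)\A_\iota$. This gives
$$\EE\max_\iota\|(\V_t\otimes\I)\A_\iota\|^2\le\frac4d\max_\iota\|\A_\iota\|^2+C\log d\cdot\EE\max_{\iota,\,i\in I_t}\|(v_i^\top\otimes\I)\A_\iota\|^2 .$$
Use this in each slot in turn, conditioning on the other slots and transposing for even $t$. We obtain
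$$\EE\|\T\|^2\le C\log^qd\sum_{J\subset\{1,\ldots,q\}}d^{-(q-\#J)}\,\EE\max_{(i_t)_{t\in J}}\|\T_J\|^2 .$$
Here $\T_J$ is the matrix of the form $\tr(\X_1\cdots\X_q)$ when $\X_t=\Z_{i_t}$ is fixed for $t\in J$ and the other slots are free.

The fixed slots form $g\le q/2$ nonempty cyclic runs, and their indices are distinct. Expanding each $\Z_i$ shows that the product along a run of length $j$ has nuclear norm at most $2^j\theta\beta^{j-1}$. If no slot is free, this bounds $|\T_J|$. Otherwise $\T_J$ is a Kronecker product with one factor for each pair of cyclically consecutive free slots, namely the product of the matrices between them. If the two slots are adjacent, they have opposite parity and the factor is an identity matrix. If they are not, the factor is arranged as a matrix or as a vector, and its operator norm is at most its Frobenius norm. In all cases $\|\T_J\|\le2^q\theta^g\beta^{\#J-g}$.

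Since $r/d^2\le1/d$ and $r^2\ge d$,
$$\EE\|\T\|^2\le C\log^{2q}d\cdot\max_{g\le q/2}d^{-q}(r^2/d)^g=C\log^{2q}d\cdot(r^2/d^3)^{q/2}.$$
Thus $k^q\,\EE\|\T\|^2\le Cd^{-\gamma q}\log^{2q}d$. Average (\ref{eq:T}) over the coloring and apply Markov's inequality. With probability $1-o(1)$, we get $|\FF(\bG_1\cdots\bG_q)|=o(1)$ for all $\pE$ simultaneously. Now (\ref{eq:a}) gives $a=o(1)$.\qed

\section{Proofs for Computational Limits}
\subsection{Proof of Proposition~\ref{prop:pcp}}
Suppose that $\M^*$ is a minimizer. Comparison with $\bL=\Y$ gives $\nu k^2\le\|\bS\|_*=k$. Let $\M^*=\U\boldsymbol\Sigma\V^\top$ be a thin singular value decomposition. Comparison with $\bL=\M^*-t\U\V^\top$ for small $t>0$ gives
$$r\le\nu\sum_{ij}|(\U\V^\top)_{ij}|\le\nu d\sqrt r .$$
Hence $\sqrt r/d\le\nu\le1/k$, which contradicts $k>d/\sqrt r$.\qed

\subsection{Proof of Theorem~\ref{thm:hard}}
Split the $2d$ rows of the instance into halves $\W_1=[x_1,\G_1]\mathbf O$ and $\W_2=[x_2,\G_2]\mathbf O$. Then
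$$\Y:=\W_1\W_2^\top=\G_1\G_2^\top+x_1x_2^\top .$$
With probability $1-o(1)$, each of $x_1,x_2$ has at most $\alpha d$ nonzero entries and squared length $(1+o(1))d$. So $x_1x_2^\top$ is $\alpha$-sparse, and it is independent of $\G_1\G_2^\top$. The assumed algorithm returns $\widehat\M$ with $\fro{\Y-\widehat\M-x_1x_2^\top}\le0.01d$.

Let $(u,v)$ be a leading pair of singular vectors of $\Y-\widehat\M$. Then $\inp u{x_1}\inp v{x_2}\ge\|x_1\|\|x_2\|-0.02d$. By the arithmetic--geometric mean inequality, $\hat x=(u,v)/\sqrt2$ satisfies $\inp{\hat x}x^2\ge(0.98-o(1))\|x\|^2$.\qed

\section{Technical Lemmas}\label{app:tools}
Below, $c$ and $C$ are absolute constants, $q\ge1$, and $\R=(\epsilon_{ij}\delta_{ij})$ is as in the proof of Lemma~\ref{lem:sample}.
\begin{enumerate}
\item[(T1)] \citep[Lemma 6.3 and Theorem 4.12]{LT}. Let $(\delta_{ij},\varphi_{ij})$ be independent pairs, where $\varphi_{ij}$ is an $L$-Lipschitz function with $\varphi_{ij}(0)=0$. For every bounded set $\mathcal W$ of matrices,
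$$\Big\|\sup_{\X\in\mathcal W}\Big|\sum_{ij}\big(\delta_{ij}\varphi_{ij}(X_{ij})-\EE\,\delta_{ij}\varphi_{ij}(X_{ij})\big)\Big|\Big\|_{L^q}\le4L\Big\|\sup_{\X\in\mathcal W}|\inp\R\X|\Big\|_{L^q}.$$
\item[(T2)] \citep{Seg}. Let a $d_1\times d_2$ matrix have i.i.d.\ centered entries, and let $q\le2\log d$. The $L^q$ norm of its operator norm is at most $C$ times the $L^q$ norm of the largest Euclidean length of a row or column.
\item[(T3)] (Talagrand's inequality in the form of \citealp{Bou}, after integrating the tail.) Let $v_j$ be independent centered vectors with $\|v_j\|\le a$ and $\sum_j\EE v_jv_j^\top\preceq v\I$. Then $\|\sum_jv_j\|$ has $L^q$ norm at most $C(\EE\|\sum_jv_j\|+\sqrt{vq}+aq)$.
\item[(T4)] \citep{ALPT}. Let $v_1,\ldots,v_N\in\RR^D$ be independent, with $N\ge D$. Suppose that for some $\psi\ge1$ we have $\|\inp{v_i}y\|_{\psi_1}\le\psi\|y\|$ for all $i,y$, and $\PP(\max_i\|v_i\|>\psi\sqrt D)\le e^{-\sqrt D}$. Then, with probability at least $1-2e^{-c\sqrt D}$,
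$$\Big\|\frac1N\sum_i(v_iv_i^\top-\EE v_iv_i^\top)\Big\|\le C\psi^2\sqrt{D/N}.$$
\item[(T5)] \citep{Tro}. Independent positive semidefinite $D\times D$ matrices $\W_i$ satisfy
$$\EE\Big\|\sum_i\W_i\Big\|\le2\Big\|\sum_i\EE\W_i\Big\|+C\log(2D)\,\EE\max_i\|\W_i\| .$$
\end{enumerate}
\end{document}
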